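# Second order rectifiability of varifolds of locally bounded anisotropic first variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Varifolds whose first variation with respect to an anisotropic integrand is a Radon measure are shown to be carried by countably many submanifolds of class 2. In codimension one this holds, on the set of positive lower density, for every varifold and every uniformly convex integrand. In arbitrary codimension it holds for quadratically exposed integrands and densities bounded from below. In the latter setting the anisotropic mean curvature of an integral varifold is that of the covering submanifolds, and varifolds stationary for a smooth integrand are covered by smooth submanifolds. An example shows that the result without density bound fails in codimension two for integrands arbitrarily close to area.

## Introduction

**Overview.** By a theorem of Menne [Men13], an integral varifold of locally bounded first variation has an approximate second order structure from which its mean curvature can be computed. The proof rests on Brakke's decay estimate [Bra78] and on approximation by multiple valued functions. Both use the monotonicity formula, which is peculiar to the area integrand, see Allard [All74]. For general surface energies, rectifiability of first order was settled by De Philippis, De Rosa and Ghiraldin [DDG18]. This paper establishes the corresponding second order theory. Higher multiplicity is allowed, and the first variation may be any Radon measure.

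**The results in the context of earlier work.** Let $m<n$ be positive integers and let $U\subset\mathbf R^n$ be open. An *integrand* is a positive function $\Psi$ on $U\times\mathbf G(n,m)$. The first variation of $\int\Psi\,dV$ has the form
$$\delta_\Psi V(X)=\int \operatorname{tr}\big(P(z,T)\,DX(z)\big)+D_z\Psi(z,T)X(z)\ dV(z,T),$$
where $P(z,T)/\Psi(z,T)$ is a linear projection onto $T$, see 1.1. If $\|\delta_\Psi V\|$ is a Radon measure, the *mean curvature* $\mathbf h_\Psi(V;\cdot)$ is the covector valued density of $-\delta_\Psi V$ with respect to $\|V\|$. For a submanifold $M$ of class 2 this gives a continuous function $\mathbf h_\Psi(M;\cdot)$ which annihilates the tangent planes of $M$.

If $m=n-1$, then $\Psi$ is called *uniformly convex* if $\Psi(z,\nu^\perp)=F(z,\nu)$ for $|\nu|=1$, where each $F(z,\cdot)$ is a norm whose Hessian at $\nu$ is positive definite on $\nu^\perp$.

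**Theorem 1** (see 3.1). *Suppose $m=n-1$, $\Psi$ is uniformly convex and of class 2, $V\in\mathbf V_m(U)$, and $\|\delta_\Psi V\|$ is a Radon measure.*

*Then countably many hypersurfaces of class 2 cover $\|V\|$ almost all of $\{z:\Theta^m_*(\|V\|,z)>0\}$.*

In any codimension, $\Psi$ is called *quadratically exposed* if for each $(z,S)$ there is an endomorphism $\Lambda$ of $\mathbf R^n$ with
$$\Lambda|S=0,\qquad \operatorname{tr}(P(z,T)\Lambda)\ge|T-S|^2\quad\text{for }T\in\mathbf G(n,m).\tag{Q}$$
This quantitative form of the atomic condition of [DDG18] is due to Jakimiuk, Kolasiński and Leśniak, see [DFT26, Definition 1]. It holds for uniformly convex integrands in codimension one, with $\Lambda$ a multiple of $F_\nu(z,\nu)\otimes\nu$ for $S=\nu^\perp$. It also holds for all integrands $C^2$ close to area, see [DT22, DFT26].

**Theorem 2** (see 5.3). *Suppose $\Psi$ is quadratically exposed and of class 3, $V\in\mathbf V_m(U)$ is rectifiable, $\Theta^m(\|V\|,\cdot)\ge1$ almost everywhere, and $\|\delta_\Psi V\|$ is a Radon measure.*

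*Then countably many $m$ dimensional submanifolds of class 2 cover $\|V\|$ almost all of $U$. If $V$ is integral, then every such submanifold $M$ satisfies*
$$\mathbf h_\Psi(V;z)=\mathbf h_\Psi(M;z)\quad\text{for }\|V\|\text{ almost all }z\in M.$$

In particular, the anisotropic mean curvature of an integral varifold is perpendicular. Moreover, two such varifolds have the same mean curvature almost everywhere on their common part.

**Theorem 3** (see 6.1). *Suppose $\Psi$ and $V$ are as in the hypotheses of Theorem 2, $\Psi$ is smooth, and $\delta_\Psi V=0$.*

*Then the covering submanifolds may be chosen of class $\infty$.*

The difference between the hypotheses of Theorems 1 and 2 cannot be removed altogether.

**Theorem 4** (see 3.2). *For $m=1$ and $n=3$, there are smooth integrands, independent of $z$ and arbitrarily $C^\infty$ close to length, which admit a stationary varifold whose set of positive density is not almost covered by countably many curves of class 2.*

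For the area integrand and integral varifolds, Theorem 2 is the main result of [Men13]. It was preceded by Brakke's perpendicularity theorem [Bra78, 5.8] and by Schätzle's work in codimension one [Sch04]. Santilli [San21] treated real densities bounded from below when the mean curvature is bounded.

For other integrands the closest results are those of Kolasiński and Santilli [KS25, KS26]. They obtain second order rectifiability, together with perpendicularity and locality statements, in codimension one. They assume that the mean curvature is bounded and that $\mathscr H^m\llcorner\operatorname{spt}\|V\|$ is absolutely continuous with respect to $\|V\|$. In arbitrary codimension, De Rosa, Firester and Tsiamis [DFT26] prove Allard's regularity theorem under (Q). It applies near points of density one when the mean curvature lies in $\mathbf L_p$ with $p>m$.

For area and integral varifolds, Theorem 3 is due to Brena, De Lellis and Franceschini [BDF25], and smoothness near almost every point has since been obtained in [OAI26]. No assertion of the latter kind is made here.

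**Outline of the proofs.** Theorem 1 requires no decay estimate. Suppose $V$ charges a part of the graph of a function $g$ which meets each hypersurface of class 2 in a null set. After blowing up, one solves $Lv\in\operatorname{sign}(v-g)$, where $L$ is the linearised Euler Lagrange operator. Since $v$ has square summable second derivatives, it differs from $g$ at most points. The varifold is then tested with the anisotropic normal of the graph of $v$, reversed below that graph. The jump has a favourable sign by convexity, as in the maximum principle of Solomon and White [SW89]. The remaining term has size one, whereas the rescaled first variation tends to zero.

The proof of Theorem 2 follows the plan of [Men13]. One first shows that the squared tilt-excess is $o(r)$, and then glues approximate solutions by a Whitney partition of unity. The multiple valued approximation is replaced by projections of the varifold and of its first height moment. These measures satisfy linear elliptic equations whose errors are quadratic in height and tilt. The other tools are:

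- a Caccioppoli inequality of the type found by De Rosa and Tione [DT22];
- a variant of Allard's strong constancy lemma [All86], proved as in [DDG18];
- the anisotropic isoperimetric inequality.

Theorem 3 uses comparison with stationary graphs, in the spirit of [BDF25].

**Organisation of paper.** Section 1 fixes notation, and Section 2 collects the results on linear equations. Theorems 1 and 4 are proved in Section 3, Theorem 2 in Sections 4 and 5, and Theorem 3 in Section 6. Appendix A contains the isoperimetric inequality.

## 1 Notation

Notation for measures and varifolds follows [Fed69] and [All72]. Put $k=n-m$. Open and closed balls are $\mathbf U(a,r)$ and $\mathbf B(a,r)$. Planes are identified with their orthogonal projections, and $(u\otimes b)w=(b\bullet w)u$. The supremum of the derivatives of $f$ of order at most $l$ is $|f|_l$. Constants implied by $\lesssim$ may depend on the point under consideration but not on the scale.

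An operator $L=\sum a_{ij}\partial_i\partial_j$ on $\mathbf R^m$ with constant square matrices $a_{ij}$ is *elliptic* if $\sum a_{ij}\xi_i\xi_j$ is invertible for $\xi\ne0$. It then has a fundamental solution $\Phi$ such that $\Phi$ and $D\Phi$ are locally summable and convolution with $D^2\Phi$ is of weak type $(1,1)$. The usual interior estimates will be used freely.

**1.1.** The endomorphism $P(z,T)$ is characterised by
$$\operatorname{tr}(P(z,T)\Lambda)=\tfrac{d}{dt}\big|_{t=0}\Psi\big(z,(1+t\Lambda)T\big)\,\big|\textstyle\bigwedge_m((1+t\Lambda)|T)\big|,$$
see [DDG18, Lemma A.2]. The right side vanishes if $\Lambda|T=0$ and equals $\Psi\operatorname{tr}(\Lambda|T)$ if $\Lambda T\subset T$. Hence $P=\Psi\Pi$, where $\Pi(z,T)$ is a projection onto $T$, in general not orthogonal. It is of class $l-1$ if $\Psi$ is of class $l$.

**1.2.** Suppose $\mu=\|\delta_\Psi V\|+\|V\|$ is a Radon measure and the part of $V$ over $\{\Theta^m_*>0\}$ is rectifiable. Let $\Sigma$ be an $m$ dimensional submanifold of class 1. The part $W$ of $V$ over $\Sigma\cap\{\Theta_*^m>0\}$ is given by a multiplicity $\theta\ge0$ on $\Sigma$.

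A point $a\in\Sigma$ is called *good* if it is a Lebesgue point of $\theta$ with $\theta(a)>0$, and the three measures
$$\|V-W\|,\qquad \mu\llcorner(U\setminus\Sigma),\qquad \big|\,\delta_\Psi V+\mathbf h_\Psi(V;a)\|V\|\,\big|$$
assign mass $o(r^m)$ to $\mathbf B(a,r)$. By [Fed69, 2.9], $\|W\|$ almost all points are good.

At a good point let $S=\operatorname{Tan}(\Sigma,a)$, and let $V_r$ be the image of $V$ under $z\mapsto(z-a)/r$. Put $\Psi_r(z,T)=\Psi(a+rz,T)$, define $P_r$ and $\Pi_r$ likewise, and let $\mu_r(A)=r^{1-m}\mu(a+rA)$. Take any linear coordinates $(x,y)\in\mathbf R^m\times\mathbf R^k$ with $S=\{y=0\}$. For compact $K$ and $X$ supported in $K$,
$$|\delta_{\Psi_r}V_r(X)|+\Big|\int\operatorname{tr}(P_rDX)\,dV_r\Big|\lesssim\int|X|\,d\mu_r,\q\mu_r(K)=O(r),\qquad\int_K|y|\,d\mu_r=o(r).\tag{1}$$

Apart from a varifold whose mass tends to zero on compact sets, $V_r$ is the graph of a function $g_r\to0$ in $C^1_{\rm loc}$, with a multiplicity tending to $\theta(a)$ in $\mathbf L_1^{\rm loc}$. Thus there is $\theta_0>0$ such that for continuous $f$ with compact support
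$$x_\#(fV_r)\to\theta_0\,f((\cdot,0),S)\,\mathscr L^m\quad\text{in total variation.}\tag{2}$$

## 2 A criterion for second order rectifiability of graphs

No varifolds occur in this section. The criterion 2.3 adapts the gluing construction of [Men13] to polynomial comparison functions.

**2.1.** Two approximation theorems for a function $v\in\mathbf W^{2,2}$ on a ball will be used.

1. Almost all of the ball is covered by countably many sets on each of which $v$ agrees with a function of class 2, see [CZ61].
2. For $\lambda\ge1$ there is $w$ with $\|w\|_{\mathbf W^{2,\infty}}\le\lambda$ and $\mathscr L^m\{w\neq v\}\lesssim\lambda^{-2}\|v\|_{\mathbf W^{2,2}}^2$, see [FJM02, Proposition A.2].

**2.2 Lemma.** *Suppose $L$ is elliptic, and $f_i$ and $b_{i,\alpha}$ are vector measures on an open ball with $Lf_i=\sum_{|\alpha|\le2}\partial^\alpha b_{i,\alpha}$. Suppose the total variations of the $b_{i,\alpha}$ are bounded, and tend to zero if $|\alpha|=2$. Let $f_i^{\rm ac}$ be the density of the absolutely continuous part of $f_i$.*

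*Then the following two statements hold.*

1. *If the $f_i$ are bounded as distributions, there is a locally summable $f$ such that, along a subsequence, $f_i\to f$ as distributions and $f_i^{\rm ac}\to f$ in measure.*
2. *If $f_i^{\rm ac}\to0$ in measure, and the $f_i-q_i$ are bounded as distributions for some polynomials $q_i$ of degree at most 2, then $f_i\to0$ as distributions.*

*Proof.* Write $f_i=h_i+\sum\partial^\alpha\Phi*b_{i,\alpha}$. The terms with $|\alpha|\le1$ are precompact in $\mathbf L_1$, because their kernels are locally summable. The $h_i$ are bounded as distributions and satisfy $Lh_i=0$, so they are precompact in $C^\infty_{\rm loc}$.

The sum of the terms with $|\alpha|=2$ is therefore a measure on the ball, and it tends to zero as a distribution. Its mollifications satisfy the weak type estimate uniformly and converge almost everywhere to its density. Hence that density tends to zero in measure. This proves the first statement.

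For the second, apply the first to $f_i-q_i$, noting that the constants $Lq_i$ are bounded. Along a subsequence of any given subsequence, $-q_i\to f$ in measure, hence uniformly. Thus $f_i\to0$. ∎

**2.3 Lemma.** *Suppose $L$ is elliptic. Then there exists $\varepsilon>0$ with the following property.*

*Let $K\subset\mathbf R^m$, $g:K\to\mathbf R^k$, $r_0>0$ and $\Gamma<\infty$. For $\xi\in K$ and $0<r\le r_0$ let $Q_{\xi,r}$ be polynomials of degree at most 2 such that*

1. *$|LQ_{\xi,r}|\le\varepsilon|D^2Q_{\xi,r}|$;*
2. *$|Q_{\xi,r}|+|DQ_{\xi,r}|\le\Gamma$ on $\mathbf B(\xi,r)$, and $Q_{\xi,r}(\xi)\to g(\xi)$ as $r\to0$;*
3. *$|Q_{\xi,r}-Q_{\xi',s}|\le\Gamma r^2$ on $\mathbf B(\xi,r)$ whenever $r/4\le s\le r$ and $|\xi-\xi'|\le4r$.*

*Then countably many graphs of class 2 cover $\mathscr H^m$ almost all of the graph of $g$.*

*Proof.* It suffices to work in a ball $B$ of radius $r_0/4$ centred in $K$. For $0<\delta<r_0/4$ let $d=\delta+\operatorname{dist}(\cdot,K)$. Choose a partition of unity $\varphi_j$ on $B$ with bounded overlap such that
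$$\operatorname{spt}\varphi_j\subset\mathbf B(x_j,d_j/2),\qquad|D^i\varphi_j|\lesssim d_j^{-i},$$
where $x_j\in B$ and $d_j=d(x_j)$, see [Fed69, 3.1.13]. Take $\xi_j\in K$ with $|\xi_j-x_j|<d_j$ and put
$$Q_j=Q_{\xi_j,2d_j},\qquad v_\delta=\textstyle\sum_j\varphi_jQ_j.$$

By the third hypothesis, $|D^i(v_\delta-Q_j)|\lesssim d_j^{2-i}$ on $B\cap\operatorname{spt}\varphi_j$ for $i\le2$. Consequently $v_\delta\to g$ on $K\cap B$ as $\delta\to0$. Moreover, with $C$ independent of $\delta$,
$$|v_\delta|+|Dv_\delta|\le C,\qquad|Lv_\delta|\le\varepsilon|D^2v_\delta|+C.$$

For $\chi\in C_c^\infty(B)$, Plancherel's theorem gives $\|D^2(\chi v_\delta)\|_2\le C_L\|L(\chi v_\delta)\|_2$. If $\varepsilon C_L\le1/2$, it follows that the $\chi v_\delta$ are bounded in $\mathbf W^{2,2}$. Hence $g$ agrees on $K\cap B$ with a Lipschitzian function in $\mathbf W^{2,2}_{\rm loc}(B)$, and 2.1 applies. ∎

## 3 Varifolds of codimension one

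This section proves Theorem 1 and shows that it does not extend to codimension two.

**3.1 Theorem.** *Suppose $m=n-1$, $\Psi$ is uniformly convex and of class 2, $V\in\mathbf V_m(U)$, and $\|\delta_\Psi V\|$ is a Radon measure.*

*Then countably many hypersurfaces of class 2 cover $\|V\|$ almost all of $\{\Theta^m_*>0\}$.*

*Proof.* Let $F_\nu$ denote the gradient of $F$ in its second variable. Then $P(z,\nu^\perp)=F(z,\nu)\mathbf 1-F_\nu(z,\nu)\otimes\nu$. As $|\nu'\bullet F_\nu(z,\nu)|\le F(z,\nu')$, one has for $\nu'\ne0$
$$\nu'\bullet P(z,\nu^\perp)F_\nu(z,\nu')=F(z,\nu)F(z,\nu')-\big(\nu'\bullet F_\nu(z,\nu)\big)\big(\nu\bullet F_\nu(z,\nu')\big)\ge0.\tag{3}$$

By [DDG18, Theorems 1.2 and 1.3], strict convexity implies that the part of $V$ over $\{\Theta_*^m>0\}$ is rectifiable. Suppose the conclusion fails. By exhaustion there are $\Sigma$ as in 1.2 and a Borel set $E\subset\Sigma\cap\{\theta>0\}$ of positive measure which meets every hypersurface of class 2 in an $\mathscr H^m$ null set.

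Let $a$ be a good point at which $E$ has density one. Use orthonormal coordinates $(x,y)$ in 1.2, with normal $e_n$. Put $F_r(z,\nu)=F(a+rz,\nu)$ and
$$a_{ij}=\partial_{\nu_i}\partial_{\nu_j}F(a,e_n),\qquad L=\textstyle\sum_{i,j\le m}a_{ij}\partial_i\partial_j.$$

*The comparison function.* Let $v_r$ minimise
$$\int_{\mathbf U(0,2)}\tfrac12\textstyle\sum a_{ij}\partial_iv\,\partial_jv+|v-g_r|\ d\mathscr L^m$$
in $\mathbf W^{1,2}_0(\mathbf U(0,2))$. Comparison with $0$ shows that $v_r\to0$ in $\mathbf W^{1,2}$. The minimality condition states that $|Lv_r|\le1$, and that $Lv_r=\operatorname{sign}(v_r-g_r)$ almost everywhere on $\{v_r\ne g_r\}$. Hence the $v_r$ are bounded in $\mathbf W^{2,2}(\mathbf U(0,1))$.

By the first part of 2.1, $v_r\neq g_r$ almost everywhere on the projection of $(E-a)/r$ within $\mathbf U(0,1)$. Fix $\lambda\ge1$ and let $w_r$ be the truncation of $v_r$ from the second part of 2.1. Let $Z_r$ be the graph of $g_r$ over $\mathbf U(0,1)\cap\{w_r=v_r\ne g_r\}$. Then, as $r\to0$,
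$$\|V_r\|(\mathbf U(0,1)\setminus Z_r)\le C\lambda^{-2}+o(1).\tag{4}$$
Here and below $C$ is independent of $r$ and $\lambda$.

*The test field.* Let $\psi=y-w_r(x)$ and $Y(z)=(F_r)_\nu(z,\operatorname{grad}\psi(z))$. Since $|\operatorname{grad}\psi|\ge1$, one has $|Y|\le C$ and $|DY|\le C\lambda$. Choose a smooth $\chi\ge0$ with $\chi(0)>0$ and compact support in the open unit ball of $\mathbf R^n$.

Test (1) with $X=\chi\tanh(\psi/t)\,Y$, where $w_r$ is temporarily replaced by its mollification at scale $t$. The term containing the derivative of $\tanh$ is nonnegative by (3). Thus
$$\int\tanh(\psi/t)\big(\chi\operatorname{tr}(P_rDY)+D\chi(P_rY)\big)\,dV_r\le Cr.$$
The integrand is bounded by $C\lambda$. As $t\to0$ it converges at almost every point of $Z_r$. Let $W_r$ be the rescaling of $W$. By (4),
$$\int_{Z_r}\operatorname{sign}(g_r-v_r)\big(\chi\operatorname{tr}(P_rDY)+D\chi(P_rY)\big)\,dW_r\le C/\lambda+o(1).\tag{5}$$

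*The limit.* Almost everywhere on $Z_r$, the first and second derivatives of $w_r$ are those of $v_r$, and $Dv_r\to0$ in measure. Moreover, $P(a,S)F_\nu(a,e_n)=0$, and the Hessian of $F(a,\cdot)$ at $e_n$ has image $S$. Therefore, up to terms which are bounded for fixed $\lambda$ and tend to zero in measure, the integrand in (5) equals
$$-\operatorname{sign}(g_r-v_r)\,\chi\,F(a,e_n)\,Lv_r=\chi\,F(a,e_n).$$
Letting $r\to0$ and using (4) once more gives $F(a,e_n)\theta(a)\int_S\chi\,d\mathscr H^m\le C/\lambda$. This is false for large $\lambda$. ∎

**3.2 Theorem.** *There is a smooth even function $f$ on $\mathbf S^2$ with the following property.*

*If $\varepsilon>0$ is small and $\Psi(\mathbf R\tau)=1+\varepsilon f(\tau)$, then there is $V\in\mathbf V_1(\mathbf R^3)$ with $\delta_\Psi V=0$ such that $\|V\|$ is the sum of an absolutely continuous measure and $\mathscr H^1\llcorner\Sigma$. Here $\Sigma$ is a curve of class 1 which meets every curve of class 2 in a null set.*

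*Proof.* Let $F$ be the positively homogeneous extension of $1+\varepsilon f$. Then $P(\tau)=\tau\otimes\operatorname{grad}F(\tau)$. Write points as $(x,y)\in\mathbf R\times\mathbf R^2$ and let $e=(1,0)$. For a unit vector $\omega\perp e$ put $\bar\omega=e\times\omega$.

*The integrand.* The function $f$ is chosen to vanish near $\pm e$ and near the equator $\mathbf S^2\cap e^\perp$. It is also required that, along each great circle through $e$, the vectors $\tau\times\operatorname{grad}f(\tau)$ lie in no closed half space through the origin.

To achieve this, use latitude $s$ and longitude $\phi$, and fix $0<s_1<s_2<\pi/2$. Near each $s_j$ select six parallels, and prescribe $(f,\partial_sf)$ along them to be $(\pm\cos\phi,0)$, $(\pm\sin\phi,0)$ and $(0,\pm1)$. As the parallels approach $s_1$ and $s_2$, the resulting vectors converge, uniformly in $\phi$, to a symmetric set spanning $\mathbf R^3$. So the requirement holds when the parallels are close enough.

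Let $\mathscr C$ be the convex cone generated by the $P(\tau)$. It will be shown that
$$B_\omega=e\otimes e+\omega\otimes\omega=P(e)+P(\omega)$$
is interior to $\mathscr C$. Otherwise there is $\Lambda\neq0$ such that $q(\tau)=\operatorname{grad}F(\tau)\bullet\Lambda\tau$ is nonnegative and vanishes at $e$ and $\omega$. Since $F$ is Euclidean near these points, $\Lambda+\Lambda^*$ annihilates both of them. Hence $\Lambda\tau=c(\bar\omega\bullet\tau)\bar\omega+w\times\tau$ for some $c\in\mathbf R$ and $w\in\mathbf R^3$.

On the great circle $\mathbf S^2\cap\bar\omega^\perp$ one has $q=\varepsilon\,w\bullet(\tau\times\operatorname{grad}f)$, so $w=0$. Now $q=c(\bar\omega\bullet\tau)(\bar\omega\bullet\operatorname{grad}F)$. The last factor is nonzero at some point of that circle, and $q$ changes sign there unless $c=0$. This contradicts $\Lambda\ne0$.

By compactness there is $0<\gamma<1$ such that all endomorphisms within distance $2\gamma$ of some $B_\omega$ belong to $\mathscr C$.

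*The curve.* Let $g:\mathbf R\to\mathbf R^2$ satisfy
$$g'(x)=\delta\sum_{j\ge0}N^{-(1-\gamma)j}\operatorname{dist}(N^jx,\mathbf Z)\,(1,0),$$
where $N$ is a large integer and $\delta>0$ is small. Then $g'$ is Hölder continuous of exponent $1-\gamma$, with norm $O(\delta)$. For $\varrho=N^{-j}$, the $j$th term yields $|g'(x')-g'(x)|\ge\delta\varrho^{1-\gamma}/16$ for $x'$ in at least half of $\mathbf B(x,\varrho)$. Thus $g'$ is nowhere approximately differentiable, and the graph $\Sigma$ of $g$ meets curves of class 2 in null sets.

*The varifold.* Let $b=\operatorname{grad}F(1,g')$ and let $b_t$ be its mollification at scale $t$. With $t=|y|$ and $\omega=(0,y/t)$ define
$$A_0=t^{-1-\gamma}(B_\omega-\gamma\,\bar\omega\otimes\bar\omega),\qquad A_1=(2\pi t)^{-1}(e\otimes\partial_tb_t-\omega\otimes\partial_xb_t).$$
Both fields are locally summable, and $|A_1|\lesssim\delta t^{-1-\gamma}$.

The divergence of $A_0$ vanishes off the axis, and its boundary term on $\{|y|=t\}$ is $O(t^{1-\gamma})$. For $A_1$ one averages over $\omega$ and integrates by parts in $(x,t)$. For $X\in C^1_c$ this gives
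$$\int\operatorname{tr}(A_0DX)\,d\mathscr L^3=0,\qquad\int\operatorname{tr}(A_1DX)\,d\mathscr L^3=-\int b\bullet\partial_xX(x,0)\,dx.$$

Apply these equations to $X\circ G$, where $G(x,y)=(x,y+g(x))$. With $A=(DG\,(A_0+A_1))\circ G^{-1}$ one obtains
$$\int\operatorname{tr}(A\,DX)\,d\mathscr L^3+\int_\Sigma\operatorname{tr}(P\,DX)\,d\mathscr H^1=0.$$
For small $\delta$ the field $A$ takes values in $\mathscr C$. By measurable selection, $A(z)=\int P\,d\sigma_z$ for measures $\sigma_z$ on $\mathbf G(3,1)$ whose mass is comparable to $\operatorname{tr}A(z)$. Let $V$ be the sum of $\mathscr L^3\otimes\sigma_z$ and the varifold of $\Sigma$. ∎

## 4 Decay of height and tilt-excess

The aim of this section is 4.3. The compactness lemma 4.2 is stated so that it also serves in Section 6.

**4.1.** Throughout Sections 4 to 6, $\Psi$ and $V$ satisfy the hypotheses of Theorem 2. Countably many sets $\Sigma$ of the following kind cover $\|V\|$ almost all of $U$: in some orthonormal coordinates $(x',y')$, the set $\Sigma$ is the graph of a function $g$ of class 1 with $\operatorname{Lip}g\le1$.

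Fix such a set $\Sigma$ and a good point $a\in\Sigma$. Multiplying $\Psi$ by a constant, assume $\Psi(a,S)=1$. Put $\Pi_0=\Pi(a,S)$ and $N=\ker\Pi_0$. In 1.2 use the coordinates
$$x=x'\circ\Pi_0,\qquad y=y'-Dg(x'(a))\circ x'.$$
They identify $S$ with $\mathbf R^m$ and $N$ with $\mathbf R^k$, and $|x-x'|\lesssim|y|$. Let $C_\varrho=\{|x|<\varrho,\ |y|<\varrho\}$.

*The blocks of $\Pi$.* Let $d=|T-S|$. From $\Pi^2=\Pi$ one sees that the diagonal blocks of $\Pi(a,T)-\Pi_0$ with respect to $S\oplus N$ are $O(d^2)$. The block $p=p(T):S\to N$ is a chart of $\mathbf G(n,m)$ at $S$, agreeing to first order with the slope of $T$. Hence there is a linear map $A:\operatorname{Hom}(S,N)\to\operatorname{Hom}(N,S)$ with
$$\Pi(a,T)=\begin{pmatrix}1&A(p)\\p&0\end{pmatrix}+O(d^2).\tag{6}$$
Since the image of $\Pi(a,T)$ is $T$, the lower right block equals $pA(p)+O(d^3)$.

Let $J(T)$ be the Jacobian of $\Pi_0|T$. Applying 1.1 to endomorphisms which map $S$ into $N$ and $N$ to $0$, one finds
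$$\Psi(a,T)=J(T)+O(d^2).\tag{7}$$

*The linearised operator.* Let $\Lambda$ satisfy (Q) at $(a,S)$. The first order term of $\operatorname{tr}(\Pi(a,T)\Lambda)$ in $p$ must vanish, so $\operatorname{im}\Lambda\subset N$. The second order term gives $\operatorname{tr}(pA(p)\Lambda)\gtrsim|p|^2$. Define $L=L_a$ by
$$(Lw)\bullet e=\operatorname{div}(A(Dw)e)\quad\text{for }w:\mathbf R^m\to\mathbf R^k,\ e\in\mathbf R^k.$$
Taking $p=v\otimes\xi$ shows that its symbol satisfies $(L(\xi)v)\bullet\Lambda v\gtrsim|\xi|^2|v|^2$. So $L$ is elliptic.

*Nearby planes.* Put $\Lambda(z,S')=2(1-\Pi(z,S'))\Lambda(1-\Pi(z,S'))$. The function $T\mapsto\operatorname{tr}(P(z,T)\Lambda(z,S'))$ is $O(|T-S'|^2)$, by the remark on diagonal blocks. As $(z,S')\to(a,S)$ it converges in $C^2$ to $2\operatorname{tr}(P(a,\cdot)\Lambda)$. Hence $\Lambda(z,S')$ satisfies (Q) for all $(z,S')$ near $(a,S)$.

*A Sobolev inequality.* Every average $\int P(a,T)\,d\sigma T$ with respect to a probability measure has rank at least $m$. Indeed, if its image lies in an $m$ plane $S'$, then (Q) at $(a,S')$ forces $\sigma$ to be the Dirac measure at $S'$. By compactness, the rank bound persists on the closed convex hull of all $P(z,T)$ with $z$ near $a$.

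Apply A.1 to $f\|V_r\|$, and use (1) and $\Theta^m\ge1$. For small $r$ and $0\le f\in C_c^1(C_1)$ this yields
$$\int f\,d\|V_r\|\lesssim\|V_r\|(\{f>0\})^{1/m}\Big(\int|Df\circ T|\,dV_r+\int f\,d\mu_r\Big).\tag{8}$$

**4.2 Lemma.** *Suppose $r_i$ and $\lambda_i$ are positive and tend to $0$. Suppose $v_i\to0$ in $C^2(\mathbf U(0,1),\mathbf R^k)$ and the functions $\psi_i=y-v_i(x)$ satisfy $\int_{C_1}|\psi_i|^2\,d\|V_{r_i}\|\le\lambda_i^2$. Assume one of the following:*

*(a) the $v_i$ are affine and $r_i=O(\lambda_i^2)$;*

*(b) $\delta_\Psi V=0$ and the graph of $v_i$ is stationary for $\Psi_{r_i}$.*

*Let $S_i(x)$ be the graph of $Dv_i(x)$. Then, with $\Gamma$ independent of the sequences,*
$$\limsup_{i\to\infty}\lambda_i^{-2}\int_{C_{7/8}}|T-S_i(x)|^2\,dV_{r_i}\le\Gamma.$$
*Moreover, there is $u$ on $\mathbf U(0,3/4)$ with $Lu=0$ and $\|u\|_2\le\Gamma$ such that, along a subsequence,*
$$\int_{C_{1/2}}|\psi_i/\lambda_i-u(x)|^2\,d\|V_{r_i}\|\to0.$$

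*Proof.* Write the index $i$ in place of $r_i$, and let $d=|T-S_i(x)|$. Let $\tilde\Pi_i(x)$ and $\Lambda_i(x)$ be the values of $\Pi$ and $\Lambda$ at $(a+r_i(x,v_i(x)),S_i(x))$.

For $e\in N$, let $Y(x)$ be either $(1-\tilde\Pi_i(x))e$ or $\Lambda_i(x)e$. In both cases $P_iY=0$ along the graph of $v_i$ with its tangent planes. For scalar functions $f$,
$$\delta_{\Psi_i}V_i(fY)=\int Df(P_iY)+fR\ dV_i,\qquad R=\operatorname{tr}(P_iDY)+D_z\Psi_i\,Y.$$
In case (a), $|R|\lesssim r_i$. In case (b), the same formula for the graph of $v_i$ shows that $R=0$ whenever $\psi_i=0$ and $d=0$. Since $DY\to0$ uniformly, in both cases
$$|R|\le o(1)\,(|\psi_i|+d+\lambda_i).\tag{9}$$

*The tilt estimate.* Take $\chi\in C_c^\infty(C_1)$ with $0\le\chi\le1$ and $\chi=1$ on $C_{7/8}$. Test with $X=\chi^2\Lambda_i\psi_i$, which is a sum of fields $fY$. By (1), $\delta_{\Psi_i}V_i(X)=o(\lambda_i^2)$.

One has $\Lambda_iD\psi_i=\Lambda_i$ and $|\Lambda_i\circ T|\lesssim d$. Hence (Q) gives
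$$\operatorname{tr}(P_i\Lambda_iD\psi_i)\ge d^2-Cr_i|\psi_i|d.$$
Also $|P_i\Lambda_i\psi_i|\lesssim(d+|\psi_i|)|\psi_i|$. Together with (9), this yields
$$\int\chi^2d^2\,dV_i\le C\int_{C_1}\chi d|\psi_i|+|\psi_i|^2\ dV_i+o(\lambda_i^2).$$
The first assertion follows.

*Compactness.* Let $u_i=\psi_i/\lambda_i$, so that $|Du_i\circ T|\lesssim d/\lambda_i$. From now on let $0\le\chi\in C_c^\infty(C_{7/8})$ equal $1$ on $C_{3/4}$. For $f_i=\chi|u_i|^2$ the quantities
$$\int f_i\,d\|V_i\|,\qquad\int|Df_i\circ T|\,dV_i,\qquad\int f_i\,d\mu_i$$
are bounded. Apply (8) to $s\circ f_i$, where $s$ is of class 1, vanishes on $[0,t]$, and satisfies $0\le s'\le1$ and $s(\tau)\ge\tau-2t$. This gives
$$\int(f_i-2t)^+\,d\|V_i\|\le Ct^{-1/m}.\tag{10}$$

For a component $u_i^\beta$ let $\rho_i=x_\#(\chi\arctan(u_i^\beta)\|V_i\|)$. Test (1) with $\zeta(x)\chi\arctan(u_i^\beta)e$, where $e\in S$. Since $P_ie-e\to0$ in $\mathbf L_1(V_i\llcorner C_1)$, one obtains $D\rho_i=a_i+\operatorname{div}b_i$, where the measures $a_i$ are bounded and $b_i\to0$ in total variation.

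Apply 2.2 to $\rho_i$ and the Laplacian. In view of the description of $V_r$ in 1.2, a subsequence of $u_i(x,g_{r_i}(x))$ converges in measure on $\mathbf U(0,3/4)$ to a function $u$. By Fatou's lemma, $\theta_0\|u\|_2^2\le1$. By (10),
$$\int\phi(z,u_i(z))\,d\|V_i\|\to\theta_0\int\phi((x,0),u(x))\,dx\tag{11}$$
whenever $\phi$ is continuous, compactly supported in $C_{3/4}$ with respect to $z$, and of at most quadratic growth in its second variable.

*The equation.* Let $p_i=D\psi_i\circ\Pi_i(z,T)|S$. For $e\in N$, Taylor expansion at $S_i(x)$ and (6) give
$$P_i(1-\tilde\Pi_i)e=A(p_i)e+O(d^2)+o(1)(d+|\psi_i|).$$
Let $f\in C_c^\infty(C_{3/4})$. Testing with $f(1-\tilde\Pi_i)e$ and using (1) and (9), one finds
$$\int Df(A(p_i)e)\,dV_i=o(\lambda_i).$$
Testing with $f\psi_i^\beta e_j$, where $e_1,\dots,e_m$ is the coordinate basis of $S$, one finds
$$\int f\,p_ie_j+\psi_i\,\partial_jf\ dV_i=o(\lambda_i).$$
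Apply the second relation to the derivatives of $f$ to eliminate $p_i$ from the first. Dividing by $\lambda_i$ and using (11) shows that $Lu=0$ as a distribution. So $u$ is smooth, and (11) gives the last assertion. ∎

**4.3 Theorem.** *In the situation of 4.1, every compact set $K$ satisfies*
$$\int_K|y|^2+|T-S|^2\ dV_r=o(r)\quad\text{as }r\to0.$$

*Proof.* Let $H(r)^2$ be the minimum of $\int_{C_1}|y-v(x)|^2\,d\|V_r\|$ over affine functions $v$, attained at $v_r$. By (2), $H(r)\to0$ and $v_r\to0$.

Fix $\varepsilon>0$. Apply 4.2 (a) along any sequence $r_i\to0$, with $\lambda_i^2=H(r_i)^2+\varepsilon r_i$. Add to $v_{r_i}$ the first order Taylor polynomial of $\lambda_iu$ at $0$. For $0<\vartheta\le1/2$ one obtains
$$\limsup_{r\to0}\frac{H(\vartheta r)^2}{H(r)^2+\varepsilon r}\le C\vartheta^2,$$
where $C$ is independent of $\vartheta$ and $\varepsilon$. Choosing $C\vartheta<1/2$ and iterating gives $\limsup_{r\to0} H(r)^2/r\le\varepsilon$. Thus $H(r)=o(r^{1/2})$.

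By (2), it follows that $|v_{r/2}-2v_r(\cdot/2)|=o(r^{1/2})$ on the unit ball. Since $Dv_r\to0$ and $rv_r(0)\to0$, summation over dyadic scales yields $|Dv_r|+|v_r(0)|=o(r^{1/2})$. This proves the estimate for $|y|^2$ on $C_1$.

The estimate for the tilt on $C_{7/8}$ follows from 4.2 (a) with $v_i=0$ and $\lambda_i^2=\varepsilon r_i$. General $K$ are reached by rescaling. ∎

## 5 An approximate second order structure in arbitrary codimension

In this section the errors in the linearised equations are estimated by means of 4.3, and Theorem 2 is deduced.

Fix $\eta\in C_c^\infty(\mathbf R^k)$ equal to $1$ near $0$. For a function $f$ of $(z,T)$ put
$$[f]_r=x_\#(\eta(y)fV_r).$$
In equations between distributions, $o(r)$ stands for a measure whose total variation on each compact set is $o(r)$.

**5.1 Lemma.** *Suppose the situation is that of 4.1. Then there is a covector $h_0$, depending only on $\Psi$, $a$ and $S$, such that $h=\mathbf h_\Psi(V;a)-h_0$ satisfies*
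$$L[y]_r=r\theta_0\,h|N+o(r)+\operatorname{div}o(r)+\operatorname{div}\operatorname{div}o(r),\tag{12}$$
$$D[J]_r=r\theta_0\,h|S+o(r)+\operatorname{div}o(r).\tag{13}$$

*Proof.* Terms containing $D\eta$ contribute $o(r)$ by 4.3. Test with $X=\zeta(x)\eta(y)e$, where $e\in\mathbf R^n$. Since $a$ is good,
$$\delta_{\Psi_r}V_r(X)=-r\theta_0\,\mathbf h_\Psi(V;a)e\int\zeta\,d\mathscr L^m+o(r)\sup|\zeta|.$$
Expand
$$P_r(z,T)=P(a,T)+r\,D_zP(a,T)z+O(r^2).$$
By (2), the second summand and the term $D_z\Psi_r\,X$ together contribute the constant distribution $-r\theta_0h_0(e)$, up to $o(r)+\operatorname{div}o(r)$. Here $h_0$ depends only on $\Psi$, $a$ and $S$. Therefore
$$\operatorname{div}[x(P(a,T)e)]_r=r\theta_0h(e)+o(r)+\operatorname{div}o(r).$$

By (6) and (7), the vector $x(P(a,T)e)$ equals $J(T)e+O(d^2)$ if $e\in S$, and $A(p)e+O(d^2)$ if $e\in N$. With 4.3, the first case gives (13).

Next test with $\zeta(x)\eta(y)y^\beta e_j$. One has
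$$x(P_re_j)=e_j+O(d+r),\qquad y(P_re_j)=pe_j+O(d^2+rd),$$
the latter because $P_r$ maps into $T$. So (1) and 4.3 yield $D[y]_r=[p]_r+o(r)+\operatorname{div}o(r)$. Inserting this into the equation for $e\in N$ gives (12). ∎

**5.2 Lemma.** *Suppose the situation is that of 4.1. Then for small $r$ there are polynomials $q_r:\mathbf R^m\to\mathbf R^k$ of degree at most 2, with $L_aq_r=0$ and coefficients $O(r^{1/2})$, such that*
$$\Big|\int\phi\cdot(y-q_r(x'))\,d\|V_r\|\Big|\lesssim r\,|\phi|_2\quad\text{for }\phi\in C_c^\infty(\mathbf R^n\cap\mathbf U(0,1)).$$

*Proof.* For a distribution $w$ on $\mathbf R^m$, let $\|w\|_*$ be the supremum of $|w(\zeta)|$ over $\zeta\in C_c^\infty(\mathbf U(0,1))$ with $|\zeta|_2\le1$. Let $E(r)$ be the distance, in this seminorm, from $[y]_r$ to the space of polynomials $q$ of degree at most 2 with $Lq=0$.

Convolve the right side of (12), with its measures restricted to $\mathbf U(0,2)$, with the fundamental solution. This gives a function $w_r$ with $Lw_r=0$ on $\mathbf U(0,2)$ and $\|[y]_r-w_r\|_*\lesssim r$. Interior estimates show that $|D^3w_r|\lesssim E(r)+r$ on $\mathbf U(0,1/2)$. The second order Taylor polynomial of $w_r$ at $0$ is annihilated by $L$.

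For fixed $\vartheta$, 4.3 implies that $[y]_{\vartheta r}=\vartheta^{-1}[y]_r(\vartheta\,\cdot)+o(r)$. Hence, for $0<\vartheta\le1/2$ and small $r$,
$$E(\vartheta r)\le C\vartheta^2E(r)+C_\vartheta r.$$
Iteration with $C\vartheta\le1/2$ gives $E(r)=O(r)$. Since $\|[y]_r\|_*=O(r^{1/2})$, the optimal polynomials $\tilde q_r$ have coefficients $O(r^{1/2})$.

By (13), there are constants $c_r$ with $\|[J]_r-c_r\|_*=O(r)$. Therefore $\|[1]_r-c_r\|_*=O(r^{1/2})$ by 4.3, and $c_r\to\theta_0$ by (2). With $q_r=\tilde q_r/c_r$ it follows that
$$\|[y-q_r(x)]_r\|_*=O(r).$$

Finally, on bounded sets,
$$|\phi(x,y)-\phi(x,0)\eta(y)|\lesssim|y||\phi|_1,\qquad|q_r(x)-q_r(x')|\lesssim r^{1/2}|y|.$$
By 4.3, the two corresponding replacements each produce an error $O(r)|\phi|_1$. ∎

**5.3 Theorem.** *Suppose $\Psi$ and $V$ satisfy the hypotheses of Theorem 2.*

*Then the following two statements hold.*

1. *Countably many $m$ dimensional submanifolds of class 2 cover $\|V\|$ almost all of $U$.*
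2. *If $M$ is such a submanifold, then $\mathbf h_\Psi(V;a)-\mathbf h_\Psi(M;a)$ vanishes on $\ker P(a,\operatorname{Tan}(M,a))$ for $\|V\|$ almost all $a\in M$. If $V$ is integral, it vanishes on all of $\mathbf R^n$.*

*Proof of the first statement.* Fix $\Sigma$ as in 4.1. For a good point $a$ let $\xi=x'(a)$, take $q_r$ from 5.2, and define
$$Q_{\xi,r}(x')=g(\xi)+Dg(\xi)(x'-\xi)+r\,q_r((x'-\xi)/r).$$
Then $L_aQ_{\xi,r}=0$ and $Q_{\xi,r}(\xi)\to g(\xi)$.

Fix a smooth $\chi\ge0$ with $\chi(0)>0$ and compact support in the open unit ball of $\mathbf R^n$. There is an integer $\Gamma$, depending on $a$, such that three estimates hold for $r\le1/\Gamma$. First, $|Q_{\xi,r}|+|DQ_{\xi,r}|\le\Gamma$ on $\mathbf B(\xi,r)$. Second, for $\phi$ as in 5.2,
$$\Big|\int\phi\big(\tfrac{z-a}r\big)\big(y'-Q_{\xi,r}(x')\big)\,d\|V\|\Big|\le\Gamma r^{m+2}|\phi|_2.\tag{14}$$
Third, by (2), all polynomials $Q$ of degree at most 2 satisfy
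$$\int\chi\big(\tfrac{z-a}r\big)|Q(x')|^2\,d\|V\|\ge\Gamma^{-1}r^m\sup_{\mathbf B(\xi,r)}|Q|^2.\tag{15}$$

Divide the good points into countably many sets with the following two properties. On each set $\Gamma$ is constant. On each set $L_a$ is so close to one fixed elliptic operator that the first hypothesis of 2.3 holds for that operator. It remains to check the third hypothesis of 2.3 on such a set.

Let $a$ and $b$ belong to it, with projections $\xi$ and $\xi'$. Suppose $|\xi-\xi'|\le4r$, $r/4\le s\le r$ and $10r\le1/\Gamma$. Then $\mathbf U(b,s)\subset\mathbf U(a,10r)$. Put $Q=Q_{\xi,10r}-Q_{\xi',s}$. Use the components of $\chi((z-b)/s)Q(x')$ as test functions in (14), both at $(a,10r)$ and at $(b,s)$, and subtract. By (15) at $(b,s)$,
$$s^m\sup_{\mathbf B(\xi',s)}|Q|^2\le Cr^{m+2}\sup_{\mathbf B(\xi',s)}|Q|,$$
where $C$ depends only on $\Gamma$, $\chi$ and $n$. Thus $|Q|\le C'r^2$ on $\mathbf B(\xi,r)$. The same bound holds for $(b,s)=(a,r)$, and the triangle inequality gives the third hypothesis. Now 2.3 applies. ∎

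*Proof of the second statement.* One may assume $M=\Sigma$. Let $a$ be a good point with $\theta(a)\ge1$. If $V$ is integral, assume also that $\theta(a)$ is an integer.

Near $a$, the varifold of $M$ with constant multiplicity $\theta(a)$ also satisfies 4.1, with the same $\theta_0$ and $h_0$. Denote its projected measures by $[\,\cdot\,]_r^M$, and put $\bar h=\mathbf h_\Psi(V;a)-\mathbf h_\Psi(M;a)$.

Let $f_r=([y]_r-[y]^M_r)/r$. By (12),
$$Lf_r=\theta_0\bar h|N+o(1)+\operatorname{div}o(1)+\operatorname{div}\operatorname{div}o(1).$$
As $M$ is of class 2, one has $g_r=O(r)$ locally. Hence $f_r=[y-g_r(x)]_r/r+o(1)$ by (2).

The measure $[y-g_r(x)]_r$ is carried by the projection of the part of $V_r$ off the graph of $g_r$. Because $\Theta^m\ge1$, this projection has Lebesgue measure $o(1)$ in $\mathbf U(0,1)$. So $f_r^{\rm ac}\to0$ in measure.

The proof of 5.2 shows that $f_r-\tilde q_r/r$ is bounded as a distribution on $\mathbf U(0,1)$. The second part of 2.2 now gives $f_r\to0$. Therefore $\bar h|N=0$.

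If $V$ is integral, let instead $f_r=([J]_r-[J]_r^M)/r$. By the area formula, $[J]_r$ has the density
$$c\sum_y\eta(y)\,\Theta^m(\|V_r\|,(x,y)),$$
where $c$ depends only on the coordinates. By integrality and 1.2, the sum equals $\theta(a)$ outside a subset of $\mathbf U(0,1)$ of measure $o(1)$. So again $f_r^{\rm ac}\to0$ in measure.

By (13), $Df_r=\theta_0\bar h|S+o(1)+\operatorname{div}o(1)$. In particular, the $f_r$ are bounded as distributions modulo constants. Taking the divergence and applying the second part of 2.2 to the Laplacian gives $f_r\to0$. Therefore $\bar h|S=0$. ∎

**5.4 Remark.** Integrality is needed for the last assertion. A plane with smooth nonconstant multiplicity has nonzero tangential mean curvature.

## 6 Application to stationary varifolds

For stationary varifolds, the iteration of 4.3 can be run with stationary graphs in place of planes. It then gives decay of every order.

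**6.1 Theorem.** *Suppose $\Psi$ and $V$ satisfy the hypotheses of Theorem 2, $\Psi$ is smooth, and $\delta_\Psi V=0$.*

*Then countably many $m$ dimensional submanifolds of class $\infty$ cover $\|V\|$ almost all of $U$.*

*Proof.* Work in the situation of 4.1 and fix an integer $l\ge3$.

*Stationary graphs.* The graph of $v$ is stationary for $\Psi_r$ precisely if $\mathscr E_r(v)=0$, where $\mathscr E_r$ is the nonparametric Euler Lagrange operator. On any ball, $\mathscr E_r$ is a map from $C^{l,1/2}$ to $C^{l-2,1/2}$ which is smooth in $(r,v)$ near $(0,0)$. One has $\mathscr E_0(0)=0$, and by (6) the differential $D\mathscr E_0(0)$ is a nonzero multiple of $L$.

Extension followed by convolution with $\Phi$ provides a bounded right inverse of $L$. The implicit function theorem therefore gives, for small $r$ and $v$, a function $\tilde v$ with
$$\mathscr E_r(\tilde v)=0,\qquad\|\tilde v-v\|_{C^{l,1/2}}\lesssim\|\mathscr E_r(v)\|_{C^{l-2,1/2}}.\tag{16}$$

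*Improvement.* Call $(r,v,\lambda)$ *admissible* if $\lambda>0$, $\mathscr E_r(v)=0$ and $|v|_l\le1$ on $\mathbf U(0,1)$, and
$$\int_{C_1}|y-v(x)|^2\,d\|V_r\|\le\lambda^2.$$
The following will be shown for a suitable constant $C$. If $(r,v,\lambda)$ is admissible and $r$ and $\lambda$ are small, then there is an admissible triple $(r/2,v',2^{-l}\lambda)$ with $|v'-2v(\cdot/2)|_l\le C\lambda$.

It suffices to find such a $v'$ along a subsequence of any admissible sequence with $r_i,\lambda_i\to0$. For such a sequence, $v_i\to0$ in $C^2$ by (2) and compactness. By interior Schauder estimates, $v_i\to0$ in $C^\infty_{\rm loc}$.

Let $u$ be given by 4.2 (b). On $\mathbf B(0,1/2)$ its norm in $C^{l,1/2}$ is bounded independently of the sequence. Since $Lu=0$, one has $\mathscr E_{r_i}(v_i+\lambda_iu)=o(\lambda_i)$ in $C^{l-2,1/2}$ there. By (16) there are solutions $\tilde v_i=v_i+\lambda_iu+o(\lambda_i)$. For large $i$, the functions $v_i'=2\tilde v_i(\cdot/2)$ have the required properties.

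*Iteration.* By (16) with $v=0$, there are admissible triples with $r$ and $\lambda$ arbitrarily small. Starting from one of them, one obtains admissible triples $(r_j,v_j,\lambda_j)$ with $r_j=2^{-j}r_0$ and $\lambda_j=2^{-jl}\lambda_0$. The functions $w_j=r_jv_j(\cdot/r_j)$ satisfy
$$|D^i(w_{j+1}-w_j)|\lesssim r_j^{l+1-i}\quad\text{on }\mathbf U(0,r_{j+1})\text{ for }i\le l.$$
Hence the $D^lw_j$ are bounded. The Taylor polynomials of $w_j$ of degree $l-1$ at $0$ converge to a polynomial $Q$, and $|w_j-Q|\lesssim r_j^l$ on $\mathbf U(0,r_j)$. Consequently
$$\int_{a+rC_1}|y(z-a)-Q(x(z-a))|^2\,d\|V\|=O(r^{m+2l}).$$

The graph of $Q$ is tangent to $S$ at $0$. Near $0$ it is therefore also a smooth graph in the coordinates $(x',y')$. By Chebyshev's inequality, $g$ has an approximate Taylor polynomial of order $l-1$ at $x'(a)$.

*Conclusion.* This holds for every $l$ at almost every point of $A=x'(\Sigma\cap\{\theta>0\})$, which may be assumed bounded. A measurable function which has approximate Taylor polynomials of order $j$ almost everywhere on $A$ agrees with a function of class $j$ outside a subset of $A$ of arbitrarily small measure, see [LT94].

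One thus finds compact sets exhausting almost all of $A$, on each of which $g$ agrees with a function of class $j$ for every $j$. These sets can be chosen so that the derivatives of the approximating functions on them do not depend on $j$. Whitney's extension theorem then provides a smooth function equal to $g$ on each of these sets. ∎

## A An isoperimetric inequality

For integrands independent of $z$, an inequality such as (8) follows from the anisotropic Michael–Simon inequality. That inequality is due to De Philippis, Gennaioli, Pigati and Rindler, after work of De Philippis and Pigati and of Firester and Tsiamis; see the account in [DFT26]. No novelty is claimed for it. A proof is included to cover integrands depending on $z$. The use of an entropy along the heat flow for questions of this kind is, to my knowledge, due to Gennaioli and Rindler.

**A.1 Theorem.** *Suppose $\mathscr K$ is a compact convex set of endomorphisms of $\mathbf R^n$, all of rank at least $m$. Then there exists $\Gamma<\infty$ with the following property.*

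*Let $M$ be a countably $m$ rectifiable Borel set, and let $\sigma=\theta\mathscr H^m\llcorner M$ be a finite measure with compact support. Let $P:\mathbf R^n\to\mathscr K$ be a Borel function and $0<s<\infty$. If $\int\operatorname{tr}(P\,DX)\,d\sigma\le s\sup|X|$ for all $X\in C^1_c$, then*
$$\sigma(\mathbf R^n)\le\Gamma\,\mathscr H^m(M)^{1/m}\,s.$$

*Proof.* By scaling assume $\sigma(\mathbf R^n)=s=1$. A positive lower bound for $\mathscr H^m(M)$ is required. Repeated indices are summed. Let $K_t$ be the heat kernel and define
$$u=K_t*\sigma,\qquad uQ=K_t*(P\sigma),\qquad u\beta_l=\partial_i(uQ_{il}),\qquad\ell=\log(t^{k/2}u).$$
Then $Q$ takes values in $\mathscr K$. Also $D^2\ell\ge-1/(2t)$, because $ue^{|z|^2/4t}$ is logarithmically convex.

*An energy bound.* The identity $(\partial_t-\Delta)(u|Q|^2)=-2u|DQ|^2$ bounds $\int_0^1\int u|DQ|^2$. The hypothesis gives $\int u|\beta|\le1$, and Jensen's inequality gives $\int u|\beta|^4\lesssim t^{-2}$. Hence $\int u|\beta|^2\lesssim t^{-2/3}$. So
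$$I(t)=\int u\,(|DQ|^2+|\beta|^2)\quad\text{satisfies}\quad\int_0^1I\,dt\lesssim1.$$

*The entropy.* There is a smooth symmetric matrix function $G=G(Q)$ near $\mathscr K$ with
$$0\le QGQ^*\le1,\qquad\operatorname{tr}(QGQ^*)=m.$$
Locally, choose $Z:\mathbf R^m\to\mathbf R^n$ such that $QZ$ is injective, and take $G=Z(Z^*Q^*QZ)^{-1}Z^*$. These choices are combined by a partition of unity.

Let $\varphi$ be smooth and nondecreasing, with $\varphi=0$ on $(-\infty,0]$ and $\varphi'=1$ on $[1,\infty)$. Put $E(t)=\int u\,\varphi(\ell)$. For fixed $t$ the set $\{\ell>0\}$ is bounded, which justifies the following integrations by parts. Since $1-QGQ^*$ is nonnegative with trace $k$,
$$E'=\int u\varphi'(\ell)\Big(\Delta\ell+\frac k{2t}\Big)\ge\int u\varphi'(\ell)\,G_{lq}Q_{il}Q_{jq}\,\partial_i\partial_j\ell.$$

Put $\nabla_l=Q_{il}\partial_i$ and $\kappa_l=\partial_iQ_{il}$. Then $\nabla_l\ell=\beta_l-\kappa_l$, and $\int u\nabla_lf=-\int u\beta_lf$ for compactly supported $f$. Let $\psi$ solve $\psi+\psi'=\varphi'$ and vanish on $(-\infty,0]$. Both $\psi$ and $\psi'$ are bounded, and $u\varphi'(\ell)\partial_j\ell=\partial_j(u\psi(\ell))$. Using
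$$Q_{il}Q_{jq}\partial_i\partial_j\ell=\nabla_l\nabla_q\ell-(\nabla_lQ_{jq})\partial_j\ell,$$
the last integral becomes
$$\int u\varphi'(\ell)G_{lq}\nabla_l(\beta_q-\kappa_q)+\int u\psi(\ell)G_{lq}\nabla_l\kappa_q+\int u\psi(\ell)\,\partial_j(G_{lq}Q_{il})\,\partial_iQ_{jq}.$$
Integrate $\nabla_l$ by parts in the first two terms. All three terms are then bounded in modulus by $CI(t)$. So $E'\ge-CI$. Since $u\le1$ at $t=1$, one has $E(1)=0$. Therefore $E(t)\le C$ for $0<t\le1$.

*Conclusion.* One may write
$$E(t)=\iint\varphi\big(\ell(z+\sqrt t\,w,t)\big)K_1(w)\,dw\,d\sigma z.$$
For $\sigma$ almost all $z$ and all $|w|\le1$, rectifiability gives
$$\liminf_{t\to0}t^{k/2}u(z+\sqrt t\,w,t)\ge c\,\theta(z),$$
where $c>0$ depends only on $n$. By Fatou's lemma, $\int\varphi(\log(c\theta))\,d\sigma\le C$. Hence $\sigma\{\theta\le C'\}\ge1/2$ for some $C'$ depending only on $\mathscr K$ and $m$. It follows that $\mathscr H^m(M)\ge1/(2C')$. ∎
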